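\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}

\begin{document}

\title[Supercritical boundary conditions on convex obstacles]{Global regularity for the wave equation with supercritical boundary conditions on convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In three space dimensions, the wave equation with the boundary condition $\partial_\nu U+|U|^{p-1}U=0$ is energy supercritical when $p>3$. We prove that if this condition is imposed on finitely many strictly convex obstacles, then smooth data of any size give global smooth solutions. This holds for every odd $p$, and even for nonlinearities of exponential growth. In every dimension and for every $p>1$, we also prove that finite energy weak solutions are unique, conserve energy and depend continuously on their data. No damping or symmetry is assumed. Both results follow from a positivity property of the space-time Dirichlet to Neumann map, which we obtain by averaging over the supporting planes of an obstacle.

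\medskip
\noindent 2020 {\em Mathematics Subject Classification.} 35L05, 35L20, 35B65, 35A02.
\end{abstract}

\maketitle

\section{Introduction}

The large data theory of the defocusing wave equation $\partial_t^2U-\Delta U+|U|^{p-1}U=0$ is governed by the energy critical exponent. In three space dimensions smooth solutions are global if $p<5$, see \cite{J}, and if $p=5$, see \cite{G}. The critical theory was extended to the exterior of a strictly convex obstacle in \cite{SS}, and to bounded domains in \cite{BLP}. Above the critical exponent the energy gives no control at small scales, and finite time blow-up of real solutions has recently been established in certain supercritical cases, see \cite{CIP}, \cite{SWZ}.

The same questions arise when the equation is linear and the nonlinearity enters through a boundary condition $\partial_\nu U+f(U)=0$, as it does for a nonlinear elastic support. For $f(r)=|r|^{p-1}r$ in $n$ space dimensions the critical exponent is $p=n/(n-2)$. There is now an additional difficulty. The Neumann problem does not satisfy the uniform Lopatinski condition, so it loses derivatives, and the loss is in general greater on a curved boundary than on a flat one, see \cite{T}. Semilinear Neumann conditions were studied in \cite{LSt}. Most later work compensates for the loss by adding damping to the boundary condition, see \cite{LT}, \cite{BL1}, \cite{BL2}. In three dimensions that theory allows sources of either sign with $p<4$, provided that the damping is strong enough, see \cite[Section 3.5]{CL}. Without damping, weak solutions of the defocusing problem can be constructed by compactness. To our knowledge, their uniqueness and the global existence of smooth solutions have been left open in this literature for every supercritical power.

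We settle both questions, the second one in dimensions two and three, when the nonlinear condition is posed on strictly convex obstacles. We regard the problem as a non-local equation on the space-time boundary, whose linear part is the Dirichlet to Neumann map. For a half-space this map is the causal square root $(\partial_t^2-\Delta)^{1/2}$. For an obstacle there is no such formula and, as in the extension method of \cite{CS}, we derive the properties of the non-local operator from the local equation solved by the extension.

To be precise, let $n\geq2$ and let $D$ be either $\R^n$ or a domain in $\R^n$ with compact smooth boundary. Let $K_1,\dots,K_m\subset D$ be disjoint compact convex bodies whose boundaries are smooth and have positive principal curvatures. We put
\[
\Omega=D\setminus(K_1\cup\dots\cup K_m),\qquad \Gamma=\partial K_1\cup\dots\cup\partial K_m,\qquad \Gamma_0=\partial D,
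\]
and we let $\nu$ be the outer unit normal of $\Omega$. Thus $\Omega$ may be bounded or unbounded, and $\Gamma_0$ may be empty. We consider real solutions of
\begin{equation}\label{P}
\begin{aligned}
\partial_t^2U-\Delta U&=0&&\text{in }\R\times\Omega,\\
\partial_\nu U+f(U)&=0&&\text{on }\R\times\Gamma,\\
U&=0&&\text{on }\R\times\Gamma_0,\\
(U,\partial_tU)|_{t=0}&=(U_0,U_1).
\end{aligned}
\end{equation}

We begin with the linear result on which the rest depends. By a \emph{causal wave} on $(-\infty,T_*)$ we mean a real function $Z\in C^\infty((-\infty,T_*);H^1(\Omega))$ which solves the wave equation, vanishes on $\Gamma_0$, and vanishes for $t\leq0$. We call it \emph{smooth} if it is $C^\infty$ with values in $H^\infty(\Omega)=\bigcap_kH^k(\Omega)$. Its Dirichlet and Neumann data on $\Gamma$ are denoted by
\[
z=Z|_\Gamma\in H^{1/2}(\Gamma),\qquad g=\partial_\nu Z|_\Gamma\in H^{-1/2}(\Gamma).
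\]
Let $\nabla_\Gamma$ be the tangential gradient and let $\nabla'=(\partial_t,\nabla_\Gamma)$. Given $\gamma,T>0$ we write
\[
\langle\varphi\rangle=\int_0^T\!\!\int_\Gamma e^{-2\gamma t}\varphi\,d\sigma dt,
\]
where $\int_\Gamma gz\,d\sigma$ is understood by duality. Let $T_0$ be half of the smallest distance between two of the sets $\Gamma_0,K_1,\dots,K_m$, with $T_0=\infty$ if $D=\R^n$ and $m=1$.

\begin{theorem}\label{T1}
Let $n\geq2$. There is $\gamma_0=\gamma_0(\Omega)\geq1$ such that the following holds. If $Z$ is a causal wave on $(-\infty,T_*)$, $0<T<\min\{T_*,T_0\}$ and $\gamma\geq\gamma_0$, then
\begin{equation}\label{pos0}
\langle gz\rangle\geq\frac\gamma2\langle z^2\rangle.
\end{equation}
If $Z$ is smooth, then also
\begin{equation}\label{pos1}
\langle\nabla'g\cdot\nabla'z\rangle\geq\frac\gamma4\langle|\nabla'z|^2\rangle.
\end{equation}
\end{theorem}

Note that $g$ is here paired with $z$, whereas the energy identity pairs it with $\partial_tz$. This is what allows us to exploit the monotonicity of $f$.

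We call $U_0,U_1\in H^\infty(\Omega)$ \emph{compatible} if the formal series $\sum_jU_jt^j/j!$, where $U_{j+2}=\Delta U_j$, satisfies both boundary conditions in \eqref{P} to infinite order at $t=0$. This condition is necessary for the existence of a smooth solution. It holds, for instance, if $f(0)=0$ and $U_0,U_1\in C_0^\infty(\Omega)$. We can now state the main result.

\begin{theorem}\label{T2}
Let $n\in\{2,3\}$, let $f\in C^\infty(\R)$, and assume that, for some $\kappa\geq1$,
\begin{equation}\label{H}
|f''(r)|\leq\kappa\bigl(\kappa+f'(r)\bigr)\quad\text{for all }r\in\R.
\end{equation}
Then \eqref{P} has a unique solution $U\in C^\infty(\R;H^\infty(\Omega))$ for all compatible data $(U_0,U_1)$.
\end{theorem}

Condition \eqref{H} holds for every polynomial of odd degree with positive leading coefficient, and also for $\sinh r$, $e^r$ and $\sin r$. For $f(r)=r^p$, $p$ odd, the mechanism is that Theorem \ref{T1} yields an a priori bound for
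\[
\int_0^T\!\!\int_\Gamma|U|^{p-1}|\nabla'U|^2\,d\sigma dt.
\]
When $n=3$, the natural rescaling $\mu^{1/(p-1)}U(\mu t,\mu x)$ multiplies this quantity by $\mu^{2/(p-1)}$. Unlike the energy, it is therefore subcritical for every $p$.

Next we turn to rough data. Let $p>1$, let $f\in C^1(\R)$, and assume that, for some $\kappa\geq1$,
\begin{equation}\label{Hw}
f'(r)\geq-\kappa,\qquad \kappa^{-1}|r|^{p+1}-\kappa\leq rf(r)\leq\kappa(1+|r|^{p+1}).
\end{equation}
Let $\mathcal V$ be the Banach space of those $\Psi\in H^1(\Omega)$ which vanish on $\Gamma_0$ and whose trace on $\Gamma$ belongs to $L^{p+1}(\Gamma)$. We say that $U$ is a \emph{weak solution} on a time interval if $(U,\partial_tU)$ is locally bounded in $\mathcal V\times L^2(\Omega)$ and, in the sense of distributions in $t$,
\begin{equation}\label{weak}
\frac{d^2}{dt^2}\int_\Omega U\Psi\,dx+\int_\Omega\nabla U\cdot\nabla\Psi\,dx+\int_\Gamma f(U)\Psi\,d\sigma=0\quad\text{for all }\Psi\in\mathcal V.
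\end{equation}
The pair $(U,\partial_tU)$ is then weakly continuous, so the initial condition makes sense. With $F(r)=\int_0^rf$, the energy is
\[
E(t)=\frac12\int_\Omega|\partial_tU|^2\,dx+\frac12\int_\Omega|\nabla U|^2\,dx+\int_\Gamma F(U)\,d\sigma.
\]

\begin{theorem}\label{T3}
Let $n\geq2$, $p>1$, and assume \eqref{Hw}. For every $(U_0,U_1)\in\mathcal V\times L^2(\Omega)$ the problem \eqref{P} has a global weak solution $U$, and every weak solution with the same data coincides with $U$ on its interval of existence. Furthermore, $E(t)$ is constant, and the map
\[
(t,U_0,U_1)\mapsto(U(t),\partial_tU(t))
\]
is continuous from $\R\times\mathcal V\times L^2(\Omega)$ to $\mathcal V\times L^2(\Omega)$.
\end{theorem}

The paper is arranged in the order of these statements. Section 2 contains the proof of Theorem \ref{T1}, and it is the only place where convexity is used. Theorem \ref{T2} is proved in Section 3. Theorem \ref{T3} is proved in Section 4, where we also give a regularity result for powers which are not odd integers.

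Finally, we describe the closest earlier work. Lebeau and Schatzman \cite{LSc} used the positivity of the causal square root of the wave operator, which can be read off from its symbol, to solve the wave equation in a half-space with a unilateral boundary condition. The idea of combining this positivity with the monotonicity of the boundary condition is theirs. For the exterior of a ball, the sign of the real part of the Helmholtz Dirichlet to Neumann map is known from properties of Hankel functions, see \cite{N}, \cite{CM}. For general strictly convex obstacles this map is usually studied through parametrices, see \cite{P} and the references therein. We use instead an average over supporting planes, in the spirit of the plane wave method of \cite{Jo}, and we need neither parametrices nor Strichartz estimates. We make no claim when the nonlinear condition is posed on other boundaries, such as the outer boundary of a ball, or about smoothness when $n\geq4$.

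\section{Proof of Theorem \ref{T1}}

We first recall some standard linear facts, see for example \cite{LM}. Every $g\in C^\infty((-\infty,T_*);H^{-1/2}(\Gamma))$ which vanishes for $t\leq0$ is the Neumann datum of a unique causal wave $Z$. The function $Z(t)$ is supported within distance $t$ of $\Gamma$, and
\begin{equation}\label{lin}
\|Z(t)\|_{H^1(\Omega)}+\|\partial_tZ(t)\|_{L^2(\Omega)}\leq C(1+t)^2\int_0^t\|\partial_tg(s)\|_{H^{-1/2}(\Gamma)}\,ds.
\end{equation}
The last estimate is Duhamel's formula after one integration by parts in time. For functions vanishing on $\Gamma_0$, and for $k\geq1$, elliptic regularity gives
\begin{equation}\label{ell}
\|Z\|_{H^{k+1}(\Omega)}\leq C_k\bigl(\|\Delta Z\|_{H^{k-1}(\Omega)}+\|Z\|_{H^1(\Omega)}+\|\partial_\nu Z\|_{H^{k-1/2}(\Gamma)}\bigr).
\end{equation}
In particular, $Z$ is smooth if $g$ is smooth.

We also need the boundary computation behind Reilly's formula \cite{R}. Let $\Sigma$ be a closed hypersurface with normal $\nu$ and let $Y$ be real and smooth. Up to curvature terms of size $O(|\nabla Y|)$, the tangential part of $\nabla^2Y\nu$ is $\nabla_\Sigma\partial_\nu Y$ and its normal component is $\Delta Y-\Delta_\Sigma Y$. Integrating by parts on $\Sigma$ we get
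\begin{equation}\label{reilly}
\int_\Sigma\nabla^2Y\nu\cdot\nabla Y=\int_\Sigma\bigl(2\nabla_\Sigma Y\cdot\nabla_\Sigma\partial_\nu Y+\partial_\nu Y\,\Delta Y\bigr)+O\Bigl(\int_\Sigma|\nabla Y|^2\Bigr),
\end{equation}
with a constant depending only on $\Sigma$.

For $t<T_0$ a causal wave is a sum of $m$ disjointly supported pieces. When extended by zero, the $j$th piece is a causal wave in $\R^n\setminus K_j$. Hence it suffices to prove Theorem \ref{T1} for one obstacle. For the rest of this section $\Omega=\R^n\setminus K$, $\Gamma=\partial K$ and $0\in K$.

\subsection{An average over supporting planes}
Let $N=-\nu$ be the outer normal of $K$. Every $x\in\overline\Omega$ can be written uniquely as $x=y+dN(y)$, where $y\in\Gamma$ and $d=d(x)$ is the distance from $x$ to $K$. Let $h(\omega)=\max_{x\in K}x\cdot\omega$ be the support function. It is convex, homogeneous of degree one, and smooth away from the origin. Moreover, $\nabla h(N(y))=y$, and $\nabla^2h(\omega)$ is positive definite on $\omega^\perp$. Given a positive weight $w\in C^\infty(S^{n-1})$, we define
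\[
k(x,r)=\int_{S^{n-1}}\bigl(x\cdot\omega-h(\omega)-r\bigr)_+^{(n-1)/2}w(\omega)\,d\omega,\qquad x\in\overline\Omega,\ r\geq0.
\]

\begin{lemma}\label{Lgeo}
The weight $w$ can be chosen so that the following holds. We have $k=0$ for $r\geq d(x)$, and $k=(d(x)-r)^{n-1}k_0$ on the closed set $\{0\leq r\leq d(x)\}$, where $k_0$ is smooth. On this set the $r$-derivatives of $k$ grow at most polynomially in $x$, and the functions
\[
B(x,r)=(-\partial_r)^{n-1}k(x,r),\qquad\beta(x)=B(x,d(x)),
\]
satisfy, for some $C_1=C_1(K)\geq1$,
\begin{equation}\label{B}
\beta=1\text{ on }\Gamma,\qquad0<\beta\leq C_1,\qquad|\partial_rB|+|\partial_r^2B|\leq C_1\beta.
\end{equation}
\end{lemma}

\begin{proof}
For $(y,\epsilon)$ in the compact set $\Gamma\times[0,1]$, and with $N=N(y)$, let
\[
\psi(\omega)=(1-\epsilon)N\cdot\omega+\epsilon\bigl(y\cdot\omega-h(\omega)\bigr).
\]
Since $y\cdot\omega\leq h(\omega)$ on the sphere, with equality only at $N$, the function $\psi$ attains its maximum $1-\epsilon$ on $S^{n-1}$ only at $N$. Its spherical Hessian there is $-A$, where
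\[
A=(1-\epsilon)I+\epsilon\nabla^2h(N)\quad\text{on }N^\perp,
\]
and $A$ is positive definite.

We claim that every $q\in[0,1-\epsilon)$ is a regular value of $\psi$ on the sphere. Suppose that $\omega$ is a critical point with value $q$. Then $\nabla\psi(\omega)=q\omega$ by Euler's identity. As $\psi$ is concave and homogeneous on $\R^n$,
\[
1-\epsilon=\psi(N)\leq\nabla\psi(\omega)\cdot N=q\,\omega\cdot N\leq q,
\]
which is a contradiction.

Now consider
\[
\Phi(y,\epsilon,q)=\int_{S^{n-1}}(\psi-q)_+^{(n-1)/2}w\,d\omega
\]
on the compact set where $0\leq q\leq1-\epsilon$, and put $\delta=1-\epsilon-q$. Near a point where $\delta>0$ the function $\Phi$ is smooth, because $\psi$ can be used as a coordinate near the level set $\{\psi=q\}$. Near a point where $\delta=0$, the Morse lemma with parameters gives coordinates $\eta\in\R^{n-1}$, covering $\{\psi\geq q\}$, in which $\psi=1-\epsilon-|\eta|^2$ and $w\,d\omega=j(y,\epsilon,\eta)\,d\eta$ with $j$ smooth. Hence
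\[
\Phi=\delta^{n-1}\int_{|\eta|<1}(1-|\eta|^2)^{(n-1)/2}j(y,\epsilon,\sqrt\delta\,\eta)\,d\eta.
\]
The last integral is smooth and even in $\sqrt\delta$, and it is therefore smooth in $\delta\geq0$. Thus $\Phi=\delta^{n-1}\Phi_0$ with $\Phi_0$ smooth on the whole compact set, and
\[
\Phi_0(y,\epsilon,1-\epsilon)=c_n\,w(N)(\det A)^{-1/2},\qquad c_n>0.
\]

If $x=y+dN(y)$ and $\epsilon=1/(1+d)$, then $x\cdot\omega-h(\omega)=\psi(\omega)/\epsilon$ and $1-\epsilon=\epsilon d$. Therefore
\[
k(x,r)=\epsilon^{-(n-1)/2}\Phi(y,\epsilon,\epsilon r),
\]
which has the stated form and growth. It also follows that
\[
|\partial_r^iB|\leq C_i\,\epsilon^{(n-1)/2},\qquad\beta=(n-1)!\,c_n\,\epsilon^{(n-1)/2}w(N)(\det A)^{-1/2}.
\]
We choose $w(\omega)=((n-1)!\,c_n)^{-1}(\det\nabla^2h(\omega)|_{\omega^\perp})^{1/2}$. Since $\epsilon=1$ on $\Gamma$, this gives \eqref{B}.
\end{proof}

\subsection{The stationary inequalities}
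In this subsection functions are complex valued, $(\varphi_1,\varphi_2)=\re\int_\Gamma\varphi_1\cdot\overline{\varphi_2}\,d\sigma$, and $\|\cdot\|$ is the norm of $L^2(\Gamma)$.

\begin{lemma}\label{Lhelm}
There is $C_2=C_2(K)\geq1$ such that the following holds. Let $\gamma=\re\lambda\geq4C_2$, let $W\in H^1(\Omega)$ solve $\Delta W=\lambda^2W$, and put $z=W|_\Gamma$, $g=\partial_\nu W$. Then
\begin{equation}\label{h0}
(g,z)\geq(\gamma-C_2)\|z\|^2.
\end{equation}
If $W\in H^\infty(\Omega)$, then also
\begin{equation}\label{h1}
(\nabla_\Gamma g,\nabla_\Gamma z)+2C_2\|g\|^2\geq\frac\gamma4\bigl(\|\nabla_\Gamma z\|^2+\|g-\lambda z\|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The sesquilinear form of $\lambda^2-\Delta$ becomes coercive after multiplication by $\bar\lambda$. Hence $W\in H^1(\Omega)$ depends continuously on $z\in H^{1/2}(\Gamma)$. By density we may assume that $z$ is smooth, and then $W\in H^\infty(\Omega)$. We may also assume that $\gamma\geq nC_1$.

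For $\omega\in S^{n-1}$ the half-space $\{x\cdot\omega>h(\omega)\}$ lies in $\Omega$. Let $\widehat W_\omega(\xi)$, $\xi\in\omega^\perp$, be the unitary Fourier transform of $W$ on its boundary plane. On the plane $x\cdot\omega=h(\omega)+s$, $s\geq0$, the Fourier transform of $W$ equals $e^{-s\zeta}\widehat W_\omega(\xi)$, where $\zeta^2=\lambda^2+|\xi|^2$ and $\re\zeta>0$. In fact $\re\zeta\geq\gamma$, since
\[
2(\re\zeta)^2=\bigl|\lambda^2+|\xi|^2\bigr|+|\xi|^2+\re\lambda^2\geq|\lambda|^2+\re\lambda^2=2\gamma^2.
\]
By Plancherel's theorem,
\begin{equation}\label{plane}
\int_{x\cdot\omega=h(\omega)+s}|W|^2=\int_{\omega^\perp}e^{-2s\re\zeta}|\widehat W_\omega(\xi)|^2\,d\xi.
\end{equation}
The set $\{d>r\}$ is covered by the half-spaces $\{\pm x_i>r/\sqrt n\}$. So \eqref{plane} implies that
\begin{equation}\label{decay}
\int_{d>r}|W|^2\,dx=O\bigl(e^{-2\gamma r/\sqrt n}\bigr)\quad\text{as }r\to\infty.
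\end{equation}
This decay justifies the differentiations under the integral sign below.

Let
\[
Q(r)=\int_\Omega k(x,r)|W(x)|^2\,dx,\qquad P(r)=(-1)^nQ^{(n)}(r),\qquad r>0.
\]
We compute $P$ in two ways. First, Fubini's theorem and \eqref{plane} give, with $c_n'>0$,
\[
Q(r)=c_n'\int_{S^{n-1}}\int_{\omega^\perp}(2\re\zeta)^{-(n+1)/2}e^{-2r\re\zeta}|\widehat W_\omega(\xi)|^2\,d\xi\,w(\omega)\,d\omega.
\]
Thus $Q$, and with it $P$, is a positive superposition of exponentials $e^{-\alpha r}$ with $\alpha\geq2\gamma$. In particular,
\begin{equation}\label{Pdec}
P'\leq-2\gamma P\quad\text{for }r>0.
\end{equation}
Second, Lemma \ref{Lgeo} gives $(-1)^{n-1}Q^{(n-1)}(r)=\int_{d>r}B|W|^2\,dx$. Put
\[
I(r)=\int_{d=r}\beta|W|^2\,d\sigma,\qquad J(r)=\int_{d>r}\beta|W|^2\,dx.
\]
Since $|\nabla d|=1$, we have $J'=-I$ and
\[
P=I-\int_{d>r}\partial_rB\,|W|^2\,dx,\qquad
P'=I'+\int_{d=r}\partial_rB\,|W|^2\,d\sigma-\int_{d>r}\partial_r^2B\,|W|^2\,dx.
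\]
Hence $P\in C^1([0,\infty))$, and by \eqref{B},
\begin{equation}\label{PI}
|P-I|\leq C_1J,\qquad|P'-I'|\leq C_1(I+J).
\end{equation}

By \eqref{Pdec} and \eqref{PI} we have $-J'\leq P(0)e^{-2\gamma r}+C_1J$. We multiply by $e^{C_1r}$ and integrate over $(0,\infty)$. There is no contribution from infinity, by \eqref{decay}, and we obtain
\[
(2\gamma-C_1)J(0)\leq P(0)\leq I(0)+C_1J(0).
\]
As $\gamma\geq2C_1$, this gives $J(0)\leq I(0)/\gamma$. Using \eqref{Pdec} and \eqref{PI} once more, now at $r=0$,
\[
-I'(0)\geq2\gamma\bigl(I(0)-C_1J(0)\bigr)-C_1\bigl(I(0)+J(0)\bigr)\geq(2\gamma-3C_1-1)I(0).
\]
Both $\beta$ and the Jacobian of $y\mapsto y+rN(y)$ are smooth, and both equal one at $r=0$. Therefore
\[
I(0)=\|z\|^2,\qquad-I'(0)=2(g,z)+O(\|z\|^2),
\]
with a constant depending only on $K$. This proves \eqref{h0}.

To prove \eqref{h1}, we apply \eqref{h0} to the Cartesian derivatives $\partial_iW$, which solve the same equation. We sum over $i$ and use \eqref{reilly} for the real and imaginary parts of $W$. After enlarging $C_2$ we get
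\[
2(\nabla_\Gamma g,\nabla_\Gamma z)+(g,\lambda^2z)\geq(\gamma-C_2)\bigl(\|\nabla_\Gamma z\|^2+\|g\|^2\bigr).
\]
Since $\lambda^2=2\gamma\lambda-|\lambda|^2$, it follows from \eqref{h0} that
\[
(g,\lambda^2z)\leq2\gamma(g,\lambda z)-(\gamma-C_2)\|\lambda z\|^2.
\]
Combining the last two inequalities,
\begin{align*}
2(\nabla_\Gamma g,\nabla_\Gamma z)&\geq(\gamma-C_2)\|\nabla_\Gamma z\|^2+\gamma\|g-\lambda z\|^2-C_2\bigl(\|g\|^2+\|\lambda z\|^2\bigr)\\
&\geq(\gamma-2C_2)\bigl(\|\nabla_\Gamma z\|^2+\|g-\lambda z\|^2\bigr)-3C_2\|g\|^2.
\end{align*}
As $\gamma\geq4C_2$, this implies \eqref{h1}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $\gamma\geq\gamma_0:=16C_2$. Fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For small $\delta>0$, let $Z_\delta$ be the causal wave on $\R$ with Neumann datum
\[
g_\delta=\chi((t-T)/\delta)\,g,
\]
and let $z_\delta$ be its trace. Then $Z_\delta=Z$ for $t\leq T$. By \eqref{lin}, $Z_\delta$ and its time derivatives grow at most polynomially in $H^1(\Omega)$. If $Z$ is smooth, then by \eqref{ell} the same is true in every $H^k(\Omega)$. We may therefore apply Lemma \ref{Lhelm} to
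\[
W=\int_0^\infty e^{-\lambda t}Z_\delta(t)\,dt,\qquad\lambda=\gamma+i\tau.
\]
We integrate in $\tau$ and use Plancherel's theorem. From \eqref{h0} we get
\[
\int_0^{T+\delta}\!\!\int_\Gamma e^{-2\gamma t}g_\delta z_\delta\geq\frac\gamma2\int_0^\infty\!\!\int_\Gamma e^{-2\gamma t}z_\delta^2.
\]
The functions $\partial_tg_\delta$ are bounded in $L^1(\R;H^{-1/2}(\Gamma))$ uniformly in $\delta$. By \eqref{lin}, $z_\delta$ is then uniformly bounded in $H^{1/2}(\Gamma)$ for $t\leq T+1$. So the interval $(T,T+\delta)$ contributes $O(\delta)$ to the left hand side, and \eqref{pos0} follows as $\delta\to0$.

If $Z$ is smooth, then \eqref{h1} gives in the same way
\[
\int_0^{T+\delta}\!\!\int_\Gamma e^{-2\gamma t}\bigl(\nabla_\Gamma g_\delta\cdot\nabla_\Gamma z_\delta+2C_2g_\delta^2\bigr)
\geq\frac\gamma4\int_0^\infty\!\!\int_\Gamma e^{-2\gamma t}\bigl(|\nabla_\Gamma z_\delta|^2+(g_\delta-\partial_tz_\delta)^2\bigr).
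\]
On $(T,T+\delta)$ we use $\nabla_\Gamma g_\delta\cdot\nabla_\Gamma z_\delta\leq\frac\gamma4|\nabla_\Gamma z_\delta|^2+\frac1\gamma|\nabla_\Gamma g_\delta|^2$. The first term is absorbed by the part of the right hand side where $t>T$, and the remaining terms on this interval are $O(\delta)$. Hence
\[
\langle\nabla_\Gamma g\cdot\nabla_\Gamma z\rangle+2C_2\langle g^2\rangle\geq\frac\gamma4\bigl\langle|\nabla_\Gamma z|^2+(g-\partial_tz)^2\bigr\rangle.
\]
To this we add $\langle\partial_tg\,\partial_tz\rangle\geq\frac\gamma2\langle(\partial_tz)^2\rangle$, which is \eqref{pos0} for $\partial_tZ$. Since
\[
2C_2g^2\leq\frac\gamma4\bigl((g-\partial_tz)^2+(\partial_tz)^2\bigr),
\]
we arrive at \eqref{pos1}. \qed

\section{Proof of Theorem \ref{T2}}

Throughout this section $n\in\{2,3\}$, $f$ is smooth and satisfies \eqref{H}, and the data are compatible. A smooth solution is one which is $C^\infty$ in time with values in $H^\infty(\Omega)$.

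We first reduce to a causal wave. Extend $U_0,U_1$ smoothly into the obstacles. By the compatibility conditions on $\Gamma_0$, the linear Dirichlet problem for the wave equation in $D$ has a solution $V\in C^\infty(\R;H^\infty(D))$ with these data. Let $v=V|_\Gamma$, and let $b=-\partial_\nu V-f(v)$ for $t>0$ and $b=0$ for $t\leq0$. The compatibility conditions on $\Gamma$ say that $b$ is smooth. Consequently, $U$ is a smooth solution on $[0,T)$ if and only if $Z=U-V$, extended by zero to $t<0$, is a smooth causal wave with
\begin{equation}\label{bd}
g=\G(z):=b+f(v)-f(v+z).
\end{equation}
We write $u=v+z$ for the trace of $U$ on $\Gamma$.

\subsection{Local existence and continuation}
Local existence is known for much more general problems, see \cite{K}. We include a proof because we need a precise continuation criterion. Let $T_1=\min\{T_0/2,1/\gamma_0\}$.

\begin{lemma}\label{Lloc}
The problem \eqref{P} has a smooth solution on some interval $[0,T]$, $T>0$, and smooth solutions are unique. If $U$ is a smooth solution on $[0,T)$, $T\leq T_1$, and $u$ is bounded, then $U$ extends as a smooth solution beyond $T$.
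\end{lemma}

\begin{proof}
For functions on $(-\infty,T)\times\Gamma$ which vanish for $t\leq0$, we put
\[
|z|_{k,T}=\|\partial_t^kz\|_{L^2((0,T)\times\Gamma)},\qquad T\leq T_1\leq1.
\]
Note that $|z|_{k,T}\leq T|z|_{k+1,T}$. Let $\mathcal N$ be the map $g\mapsto z$ for causal waves.

\emph{Step 1: estimates for $\mathcal N$ and $\G$.} By \eqref{pos0}, $\langle(\mathcal Ng)^2\rangle\leq4\gamma^{-2}\langle g^2\rangle$ for all $\gamma\geq\gamma_0$, and $\mathcal N$ extends to $L^2((0,T)\times\Gamma)$ with this bound. Taking $\gamma=1/\ell$, we see that $|\mathcal Ng|_{0,T}\leq2e\ell|g|_{0,T}$ if $g$ is supported in $[T-\ell,T]$ and $\ell\leq T$. We split a general $g$ according to the intervals $(T-2^{-i}T,T-2^{-i-1}T)$, $i\geq0$, and use the Cauchy--Schwarz inequality. This gives
\[
|\mathcal Ng|_{0,T}^2\leq CT\int_0^T(T-t)\|g(t)\|_{L^2(\Gamma)}^2\,dt.
\]
Since $\mathcal N$ commutes with $\partial_t$, it follows that
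\begin{equation}\label{N1}
|\mathcal Ng|_{k,T}^2\leq CT\int_0^T|g|_{k,t}^2\,dt,\qquad k\geq0.
\end{equation}
Next we use \eqref{ell} with $k=1$, the estimate \eqref{lin} for $Z$ and $\partial_tZ$, and interpolation of $H^{1/2}(\Gamma)$ between $L^2(\Gamma)$ and $H^{3/2}(\Gamma)$. As $\|g(t)\|_{L^2(\Gamma)}\leq|g|_{2,T}$, we obtain, for $t\leq T$,
\begin{equation}\label{N2}
\|\mathcal Ng(t)\|_{H^{3/2}(\Gamma)}\leq C\bigl(|g|_{2,T}+|g|_{2,T}^{2/3}\|g(t)\|_{H^{3/2}(\Gamma)}^{1/3}\bigr).
\end{equation}

Moser's inequality states that $\|f(\varphi)\|_{H^s}\leq C(1+\|\varphi\|_{H^s})$ for $s\geq0$, on a bounded interval or a closed manifold, where $C$ depends on $\varphi$ only through $\|\varphi\|_{L^\infty}$, see \cite[Chapter 13]{Ta}. We apply it on $(T-1,T)$ for each fixed point of $\Gamma$, and on $\Gamma$ for each fixed time. If $|z|\leq L$ for $t<T$, this gives
\begin{equation}\label{moser}
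|\G(z)|_{k,T}\leq C_{k,L}(1+|z|_{k,T}),\qquad\|\G(z)(t)\|_{H^s(\Gamma)}\leq C_{s,L}(1+\|z(t)\|_{H^s(\Gamma)}),
\end{equation}
with constants independent of $T\leq T_1$.

\emph{Step 2: regularity in time implies smoothness.} Suppose that $Z$ is a causal wave on $(-\infty,T)$ satisfying \eqref{bd}, that $z$ is bounded, and that $|z|_{k,T}<\infty$ for all $k$. We claim that $Z\in C^\infty([0,T];H^\infty(\Omega))$.

By \eqref{moser} and \eqref{lin}, $Z\in C^\infty([0,T];H^1(\Omega))$. Assume that $Z\in L^\infty(0,T;H^k(\Omega))$ for some $k\geq1$. By interpolation, all time derivatives of $Z$ belong to $L^\infty(0,T;H^{k-1}(\Omega))$. In particular this holds for $\Delta Z=\partial_t^2Z$. By \eqref{moser}, $g\in L^\infty(0,T;H^{k-1/2}(\Gamma))$. Now \eqref{ell} gives $Z\in L^\infty(0,T;H^{k+1}(\Omega))$, and the claim follows by induction.

\emph{Step 3: existence and uniqueness.} Define smooth functions by $z_0=0$ and $z_{j+1}=\mathcal N\G(z_j)$. Assume that
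\begin{equation}\label{iter}
|z_j|_{3,T}\leq1,\qquad\sup_{t\leq T}\|z_j(t)\|_{H^{3/2}(\Gamma)}\leq1.
\end{equation}
As $\dim\Gamma\leq2$, we then have $|z_j|\leq C$. By \eqref{moser}, the function $g_j=\G(z_j)$ satisfies
\[
|g_j|_{3,T}\leq C,\qquad|g_j|_{2,T}\leq CT,\qquad\|g_j(t)\|_{H^{3/2}(\Gamma)}\leq C.
\]
By \eqref{N1} and \eqref{N2}, both norms in \eqref{iter} are at most $CT^{2/3}$ for $z_{j+1}$. So if $T$ is small, then \eqref{iter} holds for all $j$. Moreover,
\[
|z_{j+1}-z_j|_{0,T}\leq CT|z_j-z_{j-1}|_{0,T},
\]
and hence, for small $T$, the sequence $z_j$ converges in $L^2$ to a bounded function $z$.

For every $k$ and $t\leq T$, \eqref{N1} and \eqref{moser} give
\begin{equation}\label{gron}
|z_{j+1}|_{k,t}^2\leq C_k\int_0^t\bigl(1+|z_j|_{k,s}^2\bigr)\,ds.
\end{equation}
By induction on $j$, $1+|z_j|_{k,t}^2\leq e^{C_kt}$. Thus $z_j$ and $g_j$ converge in all the norms $|\cdot|_{k,T}$. By \eqref{lin}, the corresponding causal waves converge to a causal wave satisfying \eqref{bd}, and this wave is smooth by Step 2. Uniqueness follows from \eqref{N1} with $k=0$, applied to the difference of two solutions on successive short time intervals.

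\emph{Step 4: continuation.} If $U$ is smooth on $[0,T)$ and $u$ is bounded, then \eqref{gron} holds for $t<T$ with $z$ in place of both $z_j$ and $z_{j+1}$. By Gronwall's inequality and Step 2, $U$ is smooth on $[0,T]$. Its Cauchy data at time $T$ are therefore compatible, and Step 3 extends the solution.
\end{proof}

\subsection{The a priori estimate}

\begin{lemma}\label{Lap}
Let $U$ be a smooth solution on $[0,T_*)$, where $T_*\leq T_0$ is finite. Then
\[
\sup_{0\leq t<T_*}\bigl(\|U(t)\|_{H^2(\Omega)}+\|\partial_tU(t)\|_{H^1(\Omega)}\bigr)\leq C,
\]
where $C$ depends only on $\Omega$, $T_*$, $U_0$, $U_1$, $\kappa$ and an upper bound for $|f(0)|+|f'(0)|$.
\end{lemma}

\begin{proof}
Let $a=f'+\kappa+1$. By \eqref{H},
\begin{equation}\label{a}
f'\geq-\kappa,\qquad a\geq1,\qquad|f'|\leq\kappa a,\qquad|a'|=|f''|\leq\kappa a.
\end{equation}
In particular $a(r')\leq e^{\kappa|r-r'|}a(r)$, so on compact sets $f$ and $f'$ are controlled by the quantities listed in the lemma. Fix $\gamma=\max\{\gamma_0,4(\kappa+1)\}$ and let $T<T_*$. All constants below are independent of $T$.

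\emph{Step 1: a bound on the boundary.} By \eqref{pos0} and \eqref{bd},
\[
\bigl\langle(f(u)-f(v))z\bigr\rangle+\frac\gamma2\langle z^2\rangle\leq\langle bz\rangle\leq\langle b^2\rangle+\langle z^2\rangle.
\]
Since $f(u)-f(v)=\int_v^ua-(\kappa+1)z$ and $\gamma/2\geq\kappa+2$, this gives
\[
\Bigl\langle z\int_v^ua(r)\,dr\Bigr\rangle\leq\langle b^2\rangle\leq C.
\]
The integrand is non-negative. Where $|z|\geq1$ it is at least $e^{-\kappa}a(u)$, and where $|z|\leq1$ we have $a(u)\leq e^\kappa a(v)\leq C$. Hence
\begin{equation}\label{a0}
\langle a(u)\rangle\leq C.
\end{equation}

For $t>0$ we have $g=-\partial_\nu V-f(u)$, and so
\[
\nabla'g=-f'(u)\nabla'z-f'(u)\nabla'v-\nabla'\partial_\nu V.
\]
By \eqref{a} the last two terms are bounded by $Ca(u)$. Therefore \eqref{pos1} gives
\[
\langle a(u)|\nabla'z|^2\rangle\leq\Bigl\langle\Bigl(f'(u)+\frac\gamma4\Bigr)|\nabla'z|^2\Bigr\rangle\leq C\langle a(u)|\nabla'z|\rangle.
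\]
By the Cauchy--Schwarz inequality and \eqref{a0}, the left hand side is bounded. Letting $T\to T_*$, we conclude that
\begin{equation}\label{key}
\int_0^{T_*}M(t)^2\,dt\leq C,\qquad\text{where }M(t)^2=\int_\Gamma a(u)\bigl(1+|\nabla'u|^2\bigr)\,d\sigma.
\end{equation}

\emph{Step 2: the second order energy.} Let
\[
\E(t)=e+\|U\|_{H^1(\Omega)}^2+\int_\Omega\bigl(|\partial_t^2U|^2+|\nabla\partial_tU|^2+L|\partial_tU|^2\bigr)\,dx+\int_\Gamma f'(u)(\partial_tu)^2\,d\sigma.
\]
Since $f'\geq-\kappa$, the trace inequality allows us to choose $L=L(\Omega,\kappa)$ so that
\[
\E\geq e+\|U\|_{H^1(\Omega)}^2+\|\partial_t^2U\|_{L^2(\Omega)}^2+\tfrac12\|\partial_tU\|_{H^1(\Omega)}^2.
\]
This energy also controls the $H^2$ norm, by the classical argument for monotone boundary conditions, see \cite{B}. Indeed, the divergence theorem, \eqref{reilly} and the boundary conditions give
\begin{align*}
\int_\Omega\bigl(|\nabla^2U|^2-|\Delta U|^2\bigr)&=\int_{\partial\Omega}\bigl(\nabla^2U\nu\cdot\nabla U-\partial_\nu U\,\Delta U\bigr)\\
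&\leq-2\int_\Gamma f'(u)|\nabla_\Gamma u|^2+C\int_{\partial\Omega}|\nabla U|^2\\
&\leq\frac12\int_\Omega|\nabla^2U|^2+C\int_\Omega|\nabla U|^2.
\end{align*}
In the last line we used $f'\geq-\kappa$ and the trace inequality. As $\Delta U=\partial_t^2U$, we have
\begin{equation}\label{H2}
\|U\|_{H^2(\Omega)}^2\leq C\E.
\end{equation}

We now differentiate $\E$ and use that $\partial_\nu\partial_tU=-f'(u)\partial_tu$ on $\Gamma$. The boundary terms containing $\partial_t^2u$ cancel, and
\[
\E'\leq C\E+\int_\Gamma f''(u)(\partial_tu)^3\,d\sigma.
\]
Put $\phi=a(u)^{1/2}$. By \eqref{a}, the last integral is at most
\[
\kappa\|\phi\|_{L^\infty(\Gamma)}\|\phi\,\partial_tu\|_{L^2(\Gamma)}\|\partial_tu\|_{L^4(\Gamma)}^2.
\]
The trace operator maps $H^1(\Omega)$ to $L^4(\Gamma)$ when $n\leq3$, and hence
\begin{equation}\label{E1}
\E'\leq C\bigl(1+M\|\phi\|_{L^\infty(\Gamma)}\bigr)\E.
\end{equation}

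\emph{Step 3: a logarithmic inequality.} We estimate $\|\phi\|_{L^\infty(\Gamma)}$ in the manner of \cite{BG}. By \eqref{a}, $\|\phi\|_{H^1(\Gamma)}\leq CM$. Since $\dim\Gamma\leq2$, the Sobolev inequality gives
\[
\|\phi\|_{L^q(\Gamma)}\leq C\sqrt q\,M\quad\text{for all }q\geq2.
\]
On the other hand, \eqref{a}, \eqref{H2} and the embedding of $H^2(\Omega)$ in $C^{1/2}(\overline\Omega)$ show that
\[
|\log\phi(x)-\log\phi(x')|\leq\frac\kappa2|u(x)-u(x')|\leq C\E^{1/2}|x-x'|^{1/2},\qquad x,x'\in\Gamma.
\]
So $\phi\geq\frac12\max_\Gamma\phi$ within distance $c/\E$ of a maximum point, and thus on a subset of $\Gamma$ of measure at least $c\E^{-2}$. Choosing $q=2\log\E$, we obtain
\[
\|\phi\|_{L^\infty(\Gamma)}\leq C\E^{2/q}\|\phi\|_{L^q(\Gamma)}\leq CM\sqrt{\log\E}.
\]
Inserting this in \eqref{E1} gives
\[
\frac d{dt}\sqrt{\log\E}\leq C(1+M^2).
\]
By \eqref{key}, $\E$ is bounded on $[0,T_*)$. Together with \eqref{H2}, this proves the lemma.
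\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Let $[0,T_*)$ be the maximal forward interval of existence of the unique smooth solution, and suppose that $T_*<\infty$. The Cauchy data of a smooth solution are compatible at every time, and $T_1$ depends only on $\Omega$. After moving the origin of time we may therefore assume that $T_*\leq T_1$. By Lemma \ref{Lap}, $U$ is bounded in $H^2(\Omega)\subset L^\infty(\Omega)$ on $[0,T_*)$. By Lemma \ref{Lloc} it extends beyond $T_*$, which is a contradiction. Negative times are treated by replacing $U_1$ with $-U_1$. \qed

\section{Proof of Theorem \ref{T3}}

Here $n\geq2$ is arbitrary and $f$ satisfies \eqref{Hw}. In particular,
\begin{equation}\label{F}
|f(r)|\leq C(1+|r|^p),\qquad c|r|^{p+1}-C\leq F(r)\leq C(1+|r|^{p+1}).
\end{equation}

We begin with uniqueness. By translating and reversing time, it suffices to consider two weak solutions $U^1,U^2$ on $[0,T_*)$, $T_*\leq T_0$, with the same data. Let $Z=U^1-U^2$, $z=Z|_\Gamma$ and $g=f(U^2)-f(U^1)$ on $\Gamma$, and extend these functions by zero to $t<0$. Let $Z_\epsilon,z_\epsilon,g_\epsilon$ be their convolutions in time with a mollifier supported in $(0,\epsilon)$. Then $Z_\epsilon$ is $C^\infty$ with values in $\mathcal V$. Since the Cauchy data of $Z$ vanish, \eqref{weak} gives
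\begin{equation}\label{moll}
\int_\Omega\bigl(\partial_t^2Z_\epsilon\,\Psi+\nabla Z_\epsilon\cdot\nabla\Psi\bigr)\,dx=\int_\Gamma g_\epsilon\Psi\,d\sigma,\qquad\Psi\in\mathcal V,\ t<T_*.
\end{equation}
In particular, $Z_\epsilon$ is a causal wave. For $\Psi=Z_\epsilon(t)$ the left hand side of \eqref{moll} is the pairing of $\partial_\nu Z_\epsilon$ with $z_\epsilon$. So \eqref{pos0} gives $\langle g_\epsilon z_\epsilon\rangle\geq\frac\gamma2\langle z_\epsilon^2\rangle$ for every $T<T_*$.

As $\epsilon\to0$, we have $z_\epsilon\to z$ in $L^{p+1}$ and $g_\epsilon\to g$ in $L^{(p+1)/p}$ on $(0,T)\times\Gamma$. Since $f'\geq-\kappa$, we obtain
\[
\frac\gamma2\langle z^2\rangle\leq\langle gz\rangle\leq\kappa\langle z^2\rangle.
\]
For large $\gamma$ this forces $z=0$, and hence $g=0$. By \eqref{moll}, $Z_\epsilon$ then has zero Neumann datum. Thus $Z_\epsilon=0$ for all $\epsilon$, and $U^1=U^2$.

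Existence follows from the usual Galerkin method, see \cite{L}. We give the compactness argument since we shall use it twice. The space $\mathcal V$ is separable, reflexive and dense in $L^2(\Omega)$. Take increasing finite dimensional subspaces $\mathcal V_j\ni U_0$ with dense union. Let $U^j$ solve \eqref{weak} in $\mathcal V_j$, with initial position $U_0$ and with initial velocity the $L^2$ projection of $U_1$. The energy of $U^j$ is conserved. By \eqref{F}, $U^j$ is therefore global, and $(U^j,\partial_tU^j)$ is bounded in $\mathcal V\times L^2(\Omega)$ on bounded time intervals.

On such intervals the functions $U^j$ are uniformly Lipschitz with values in $L^2(\Omega)$. For fixed $\Psi\in\bigcup_i\mathcal V_i$ and large $j$, the functions $t\mapsto\int_\Omega\partial_tU^j\Psi$ are uniformly Lipschitz as well. By the Arzel\`a--Ascoli theorem there are a subsequence and a function $U$ such that
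\begin{equation}\label{wconv}
(U^j,\partial_tU^j)(t_j)\rightharpoonup(U,\partial_tU)(t)\quad\text{in }\mathcal V\times L^2(\Omega),\quad\text{whenever }t_j\to t.
\end{equation}
The trace operator is compact from $H^1(\Omega)$ to $L^2(\Gamma)$. So $U^j(t_j)\to U(t)$ in $L^2(\Gamma)$, and $f(U^j(t_j))\rightharpoonup f(U(t))$ in $L^{(p+1)/p}(\Gamma)$. Hence $U$ is a weak solution with the given data.

Each of the three terms in the energy is lower semicontinuous along \eqref{wconv}, the last one by Fatou's lemma. Thus $E(t)\leq E(0)$ for all $t\in\R$. We can repeat the construction from any initial time $t$, with data $(U,\partial_tU)(t)$. By uniqueness it produces the same solution, and so $E(0)\leq E(t)$. This proves conservation of energy.

To prove continuity, now let $U^j$ be weak solutions whose data converge to $(U_0,U_1)$ in $\mathcal V\times L^2(\Omega)$. The compactness argument applies again, and by uniqueness \eqref{wconv} holds for the whole sequence. Since energy is conserved, the energy of $U^j$ at time $t_j$ converges to $E(t)$. By lower semicontinuity, each of its three terms must converge separately.

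The first two terms give strong convergence of $\partial_tU^j(t_j)$ and $\nabla U^j(t_j)$ in $L^2(\Omega)$. The third term, together with Scheff\'e's lemma, gives convergence of $F(U^j(t_j))$ in $L^1(\Gamma)$. By \eqref{F} and Vitali's theorem, $U^j(t_j)\to U(t)$ in $L^{p+1}(\Gamma)$. Finally, integrating $\partial_tU^j$ in time and using dominated convergence, we get $U^j(t_j)\to U(t)$ in $L^2(\Omega)$. \qed

\begin{remark}
Let $\Omega$ be the exterior of one strictly convex obstacle in $\R^3$, let $f(r)=|r|^{p-1}r$ with any real $p\geq2$, and let $U_0,U_1\in C_0^\infty(\Omega)$. Then the weak solution belongs to $L^\infty_{\rm loc}(\R;H^2(\Omega))$, and in particular it is bounded on bounded time intervals. Indeed, the smooth functions
\[
f_\epsilon(r)=p\int_0^r(\epsilon^2+s^2)^{(p-1)/2}\,ds,\qquad0<\epsilon\leq1,
\]
satisfy \eqref{H} with $\kappa=p$, and the data are compatible for each of them. Since $T_0=\infty$, Lemma \ref{Lap} bounds the solutions given by Theorem \ref{T2} on every bounded time interval, uniformly in $\epsilon$. Along a subsequence they converge weakly, with locally uniform convergence of the traces, to a weak solution for $f$. By Theorem \ref{T3} this is the only weak solution.
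\end{remark}

\end{document}
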